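\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\mathbf w}

\begin{document}
\title{Irreducible Artin groups of infinite type are acylindrically hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the acylindrical hyperbolicity conjecture for all Artin groups. It follows that an Artin group with no spherical factor is $C^*$-simple, and so has no nontrivial amenable normal subgroup, central or otherwise. The $K(\pi,1)$-conjecture is not used.
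\end{abstract}
\maketitle

\section{Introduction}
Fix a finite set $S$ and labels $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for distinct $s,t\in S$. These data define the \emph{Artin group}
$$A=\langle S\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\rangle,$$
and adding the relations $s^2=1$ gives the Coxeter group $W$. For $T\subseteq S$ we write $A_T$ and $W_T$ for the subgroups generated by $T$. By \cite{vdL}, $A_T$ is the Artin group on $T$, and $A_T\cap A_R=A_{T\cap R}$. We call $T$ and $A_T$ \emph{spherical} when $W_T$ is finite, and of \emph{infinite type} when it is not. The pairs with $m_{st}\geq3$ are the edges of the \emph{Coxeter diagram}. The components of this graph split $A$ as a direct product of \emph{irreducible} factors.

The group $W$ acts by reflections on the real vector space $V$ with basis $(\alpha_s)_{s\in S}$, preserving the form given by $\langle\alpha_s,\alpha_s\rangle=2$ and $\langle\alpha_s,\alpha_t\rangle=-2\cos(\pi/m_{st})$. An irreducible Artin group of infinite type is \emph{affine} if this form is positive semidefinite, and \emph{indefinite} otherwise.

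Each spherical irreducible factor contributes a copy of $\Z$ to the center of $A$ \cite{BS,Del}, and nothing else is expected to contribute.

\begin{conj}[The Center Conjecture]\label{conj:center}
If $A$ has no spherical factor, then $Z(A)=\{1\}$.
\end{conj}

Jankiewicz and Schreve \cite{JS} proved this for the Artin groups that satisfy the $K(\pi,1)$-conjecture. A proof of the $K(\pi,1)$-conjecture in general, and hence of Conjecture~\ref{conj:center}, has recently been announced by OpenAI \cite{OAa}.

A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space \cite{Osin}. Finiteness of the center is one of the weakest consequences of this property, and the following conjecture offers a geometric reason for Conjecture~\ref{conj:center}. See \cite{CMM} for its history.

\begin{conj}[The Acylindrical Hyperbolicity Conjecture]\label{conj:ah}
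If $A$ is irreducible and $|S|\geq 2$, then $A/Z(A)$ is acylindrically hyperbolic.
\end{conj}

Calvez and Wiest settled the spherical case \cite{CW}, Calvez the affine case \cite{Cal}, and Vaskou the $2$-dimensional case \cite{Vas}. Extending work of Charney and Morris-Wright \cite{CM}, Kato and Oguni proved the conjecture whenever some $m_{st}$ is infinite \cite{KO}. The same class is obtained in \cite{OAb} from the parabolic intersection theorem proved there. These results leave out the indefinite groups of dimension at least $3$ whose labels are all finite. We treat all indefinite groups at once, and obtain:

\begin{thm}\label{t:main}
Every irreducible Artin group of infinite type is acylindrically hyperbolic and has trivial center. Hence Conjecture~\ref{conj:ah} is true.
\end{thm}

This strengthens the conclusion of the theorem of \cite{JS}, and dispenses with its hypothesis.

\begin{cor}\label{cor:simple}
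The following are equivalent for an Artin group $A$.
\begin{enumerate}[label=(\alph*)]
\item $A$ has no spherical factor.
\item The reduced $C^*$-algebra of $A$ is simple.
\item Every amenable normal subgroup of $A$ is trivial.
\item Every nontrivial conjugacy class of $A$ is infinite.
\item The center of $A$ is trivial.
\end{enumerate}
\end{cor}

A \emph{Coxeter element} of $A$ is a product of all the elements of $S$, each used once, in any order. In the indefinite case we show that each Coxeter element is a loxodromic WPD element for an action on a quasi-tree (Theorem~\ref{thm:general}). This has the following consequence.

\begin{cor}\label{cor:morse}
In an indefinite Artin group every Coxeter element is Morse, and its nontrivial powers have infinite cyclic centralizers.
\end{cor}

The argument of \cite{JS} represents $A$ by multitwists on a surface. We use spherical twists on a triangulated category instead. There the dimension of a $\Hom$ space serves as an intersection number, as in \cite{KS,BK}, and its logarithm defines a left-invariant metric on $A$.

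In Section~\ref{sec:metric} we show that this metric is proper. The main point is that the action is faithful, and the method is that of \cite{OAa,OAb}: harmonic heights on spherical cosets, and the plan of lowering a path past its tied segments, come from those papers. We need the result in a different category and prove it in full, treating the spherical cosets by folding Coxeter complexes. No statement from \cite{OAa,OAb} is assumed.

The main new step is in Section~\ref{sec:dynamics}. There we show that the axis of a Coxeter element has a contraction property like the one Minsky found for pseudo-Anosov axes in Teichm\"uller space \cite{Min}. Section~\ref{sec:main} turns this into an action on a quasi-tree.

\section{Representations of Artin groups by spherical twists}\label{sec:rep}
Unless we say otherwise, $A$ is irreducible and indefinite. Inequalities between vectors are meant coordinatewise, and $|v|$ is the $\ell^1$-norm. For $w\in W$, we denote by $\w\in A$ the element spelled by any reduced word for $w$.

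We first unfold the Coxeter diagram to a graph without labels, in the manner of \cite{CP,HL}. For an edge $e$ with finite label $m$, let $\Lambda_e$ be the path with vertices $1,\dots,m-1$, and give $j$ the weight $\sin(j\pi/m)$. For an edge with label $\infty$, let $\Lambda_e$ be a triangle with all weights $1$. Form a graph on the set $S\times\prod_e\Lambda_e$ by joining $(s,j)$ to $(t,j')$ when $e=\{s,t\}$ is an edge, $j_e$ is adjacent to $j'_e$, and the other coordinates of $j$ and $j'$ agree. Let $\omega(s,j)>0$ be the product of the weights of the $j_e$.

Let $\widetilde\Gamma$ be one component of this graph and $I$ its vertex set. Write $I(s)$ and $I(T)$ for the sets of vertices lying over $s$ and over $T$. Each $I(s)$ is nonempty and spans no edge, and for $s\neq t$:
\begin{itemize}
\item the weights of the neighbors in $I(s)$ of a vertex $r\in I(t)$ add up to $2\cos(\pi/m_{st})\,\omega(r)$;
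\item if $m_{st}<\infty$, then $I(s)\cup I(t)$ spans a disjoint union of paths with $m_{st}-1$ vertices each.
\end{itemize}
By the second property and \cite[Lem 5.8]{BS}, $s\mapsto\prod_{r\in I(s)}r$ defines a homomorphism from $A$ to the Artin group with Coxeter diagram $\widetilde\Gamma$, all of whose edges have label $3$.

View the zigzag algebra of $\widetilde\Gamma$ \cite{HK} over the field $\mathbb F_2$ as a dg algebra with zero differential and arrows in degree $1$. Let $\D$ be its perfect derived category, generated by the projectives $P_r$ for $r\in I$. We write $\Hom^j(E,F)=\Hom(E,F[j])$, and we use the following standard properties.
\begin{enumerate}[label=(D\arabic*)]
\item The graded space $\Hom^*(P_r,P_{r'})$ is $\mathbb F_2$ in degrees $0$ and $2$ if $r=r'$, is $\mathbb F_2$ in degree $1$ if $r,r'$ are adjacent, and is zero otherwise. The algebra is symmetric, so $\Hom^j(E,F)$ is dual to $\Hom^{2-j}(F,E)$ for all $E,F$.
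\item There is a bounded $t$-structure on $\D$ whose heart $\HH$ has finite length, with simple objects the $P_r$ \cite{Sch}. We call the cohomology objects $H^l(E)\in\HH$ the \emph{layers} of $E$. Superscripts, as in $\D^{\leq0}$ or $\D^{[0,1]}$, restrict the degrees of the nonzero layers.
\item The spherical twists in the $P_r$ are autoequivalences, and up to isomorphism they satisfy the Artin relations of $\widetilde\Gamma$ \cite{ST}.
\end{enumerate}
So $A$ acts on $\D$ by autoequivalences defined up to isomorphism. The action of $s\in S$ is given by the triangle
\begin{equation}\label{eq:twist}
\bigoplus_{r\in I(s)}\bigoplus_{j}\Hom^j(P_r,E)\otimes P_r[-j]\longrightarrow E\longrightarrow sE .
\end{equation}
In particular $sP_r=P_r[-1]$ for $r\in I(s)$, and $sP_r\in\HH$ for all other $r$.

The Grothendieck group of $\D$ is $\Z^I$, with basis $\varepsilon_r=[P_r]$. The Euler form $\chi$ is the Cartan form of $\widetilde\Gamma$, and the twist in $P_r$ acts as the reflection in $\varepsilon_r$. Define $\wt\colon\R^I\to V$ by $\wt(\varepsilon_r)=\omega(r)\alpha_s$ for $r\in I(s)$, and abbreviate $\wt([E])$ to $\wt E$. The first property of the unfolding gives
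$$\langle\wt v,\alpha_s\rangle=\sum_{r\in I(s)}\omega(r)\chi(v,\varepsilon_r),\qquad\text{and so}\qquad \wt(sE)=s\wt E.$$

Since $A$ is indefinite, the Perron--Frobenius theorem provides $z\in V$ with positive coordinates and $\langle z,\alpha_s\rangle<0$ for all $s$. The vector with coordinates $\omega(r)z_s$, for $r\in I(s)$, pairs negatively with every $\varepsilon_r$. After perturbing and rescaling it, we obtain $u\in\Z_{>0}^I$ with $\chi(u,\varepsilon_r)\leq-1$ for all $r$. We fix $u$ and set
$$X=\bigoplus_{r\in I}P_r^{\oplus u_r}.$$
Note that $\langle\wt X,\alpha_s\rangle<0$ for all $s\in S$.

For $T\subseteq S$, let $\HH_T$ consist of the objects of $\HH$ whose composition factors are indexed by $I(T)$. Let $\D_T$ consist of the objects whose layers all lie in $\HH_T$.

\begin{lem}\label{lem:support}
If $a\in A_T$ and $r\notin I(T)$, then $P_r$ has the same multiplicity in $H^l(E)$ and in $H^l(aE)$. In particular $A_T$ preserves $\D_T$.
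\end{lem}
\begin{proof}
Apply the long exact sequence of layers to \eqref{eq:twist} for each $s\in T$.
\end{proof}

\begin{lem}\label{lem:amplitude}
Let $w\in W$.
\begin{enumerate}[label=(\alph*)]
\item $\w\HH\subseteq\D^{[0,1]}$ and $\w^{-1}\HH\subseteq\D^{[-1,0]}$.
\item Each $M\in\HH$ fits in an exact sequence $0\to M'\to M\to M''\to0$ in $\HH$ with $\w M'=H^0(\w M)$ and $\w M''=H^1(\w M)[-1]$.
\item For $r\in I(s)$, the object $\w P_r$ lies in $\HH$ if $\ell(ws)>\ell(w)$, and in $\HH[-1]$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\w\HH\subseteq\D^{[0,1]}$. Then $\w\D^{\geq0}\subseteq\D^{\geq0}$ and $\w\D^{\leq0}\subseteq\D^{\leq1}$, and taking orthogonals gives the rest of (a). Apply $\w^{-1}$ to the truncation triangle of $\w M$. We get a triangle $M'\to M\to M''$ with $M'\in\D^{[-1,0]}$ and $M''\in\D^{[0,1]}$, and the long exact sequence puts both in $\HH$. This is (b). When $M=P_r$, one of $M',M''$ is zero. The sign of $\wt(\w P_r)=\omega(r)w\alpha_s$ tells us which, and (c) follows.

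It remains to prove $\w\HH\subseteq\D^{[0,1]}$, which we do by induction on length. Suppose it holds for $w$, and let $\ell(ws)>\ell(w)$. For $r\in I(s)$ we have $\w sP_r=\w P_r[-1]\in\HH[-1]$ by (c). For the other $r$ we have $\w sP_r\in\w\HH$. So it holds for $ws$.
\end{proof}

Define the \emph{mass vector}, the \emph{mass} and the \emph{intersection number} by
$$x(E)=\sum_l[H^l(E)]\in\Z^I_{\geq0},\qquad |E|=|x(E)|,\qquad i(E,F)=\sum_j\dim\Hom^j(E,F).$$
The intersection number is symmetric and $A$-invariant.

\begin{lem}\label{lem:intersection}
For all $E,F\in\D$ we have
$$-\chi(x(E),x(F))\leq i(E,F)\leq 2|E||F|.$$
In particular $|E|\leq i(X,E)\leq2|X||E|$.
\end{lem}
\begin{proof}
The upper bound holds for the $P_r$, and $i$ is subadditive on triangles. For the lower bound we use, as in \cite{IU}, the spectral sequence of the truncation filtrations,
$$E_2^{p,q}=\bigoplus_l\Hom^p(H^l(E),H^{l+q}(F))\ \Longrightarrow\ \Hom^{p+q}(E,F).$$
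By duality it is concentrated in the columns $p=0,1,2$, so the column $p=1$ survives. Finally, $\dim\Hom^1(M,N)\geq-\chi([M],[N])$ for $M,N\in\HH$.
\end{proof}

For distinct $g,g'\in A$ put
$$d(g,g')=\log\big(2\,i(gX,g'X)\big).$$
Lemma~\ref{lem:intersection} gives $i(E,F)\leq2\,i(E,X)\,i(X,F)$, so $d$ is a left-invariant metric on $A$. We write $\approx$ for equality up to a uniformly bounded additive error. The same lemma gives
\begin{equation}\label{eq:metric}
d(g,g')\approx\log|g^{-1}g'X|.
\end{equation}

\section{Properness of the metric}\label{sec:metric}
In this section we prove that the balls of $d$ are finite.

A vector $v\in V$ is \emph{subharmonic} on $T$ if $\langle v,\alpha_t\rangle\leq0$ for all $t\in T$, and \emph{harmonic} on $T$ if these are all equalities. For spherical $T$, let $v^T$ be the unique vector that is harmonic on $T$ and agrees with $v$ outside $T$. The inverse of the Gram matrix of $T$ has nonnegative entries. So the linear map $v\mapsto v^T$ preserves the order, and $v\leq v^T$ whenever $v$ is subharmonic on $T$.

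We begin inside one spherical subgroup. Fix a spherical set $T\neq\emptyset$ and an object $E$ with $H^l(E)\in\HH_T$ for all $l>0$. Let $\Delta=\Delta_T$ be the lift of the longest element of $W_T$. For $b,b'\in A_T$ write $b\preceq b'$ if $b'b^{-1}$ is positive. Set
$$U=\{a\in A_T\mid aE\in\D^{\leq0}\},\qquad J=\Delta^{-1}U.$$
Tests of this kind on extreme degrees go back to Brav and Thomas \cite{BT}.

\begin{lem}\label{lem:directed}
The sets $U$ and $J$ are nonempty and closed downward under $\preceq$. Any two elements of $J$ have an upper bound in $J$. If $s\in T$ and $sb\in J$, then $\Hom^j(P_r,bE)=0$ for all $r\in I(s)$ and $j\geq1$.
\end{lem}
\begin{proof}
The layers of $aE$ in positive degrees lie in $\HH_T$, so $a\in U$ if and only if $\Hom(aE,\D_T^{\geq1})=0$. By Lemma~\ref{lem:amplitude}(c), the autoequivalence $\Delta[1]$ of $\D_T$ is $t$-exact. Hence
$$J=\{b\in A_T\mid \Hom(bE,\D_T^{\geq0})=0\},$$
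and $\Delta^{-n}$ lies in $U$ and $J$ for large $n$. Positive elements map $\D_T^{\geq0}$ into itself, so both sets are closed downward. If $sb\in J$ and $r\in I(s)$, then $\Hom(bE,P_r[j])=\Hom(sbE,P_r[j-1])=0$ for $j\leq1$. Duality gives the last assertion.

Suppose that $sb,tb\in J$, and let $F\in\D_T^{\geq0}$. By Lemmas~\ref{lem:support} and~\ref{lem:amplitude}, the object $\Delta_{\{s,t\}}^{-1}F$ lies in $\D_T^{\geq-1}$, and its layer in degree $-1$ lies in $\HH_{\{s,t\}}$. So it receives no nonzero map from $bE$. Thus $J$ contains $\Delta_{\{s,t\}}b$, which is the least upper bound of $sb$ and $tb$ \cite{BS,Del}.

Any two elements of $J$ lie in a finite interval $[\Delta^{-n},\Delta^n]$. We have just shown that the moves $b\to sb$ are locally confluent on the intersection of $J$ with this interval. Every element of the intersection is reached from $\Delta^{-n}$ by such moves, so Newman's diamond lemma gives the upper bound.
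\end{proof}

Let $\XX=\XX(T,E)$ be the simplicial complex whose simplices are the cosets $A_Ra$ with $R\subsetneq T$ and $a\in U$. The vertices of $A_Ra$ are the cosets $A_{T-t}a$ for $t\in T-R$. Put $h=(\wt H^0(E))^T$. By Lemma~\ref{lem:support}, the vector
$$e(a)=\wt H^0(aE)-h$$
lies in $V_T=\operatorname{span}\{\alpha_t\mid t\in T\}$, and its coordinate $e_t(a)$ depends only on the vertex $A_{T-t}a$. We call this number the \emph{label} of the vertex, and call a vertex \emph{negative} if its label is. The link of a vertex $A_{T-t}a$ with label $0$ is $\XX(T-t,aE)$, with the same labels, because $(\wt H^0(aE))^{T-t}=h$.

If $b\in J$ and $w\in W_T$, then $\w b\preceq\Delta b$, so $\w b\in U$. For fixed $b$, the maximal simplices $\w b$ form a copy $\Sigma_b$ of the Coxeter complex of $W_T$. These copies cover $\XX$. Let $\Omega\subseteq V_T^*$ be the cone of functionals that are nonnegative on every $\alpha_t$. We identify the simplex $\w b$ of $\Sigma_b$ with the cone $w^{-1}\Omega$, and represent each vertex by a point on the corresponding ray.

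The function in the next lemma is essentially the support function of a Harder--Narasimhan polytope in the sense of \cite{BKT}.

\begin{lem}\label{lem:fold}
For $b\in J$, define a convex function on $V_T^*$ by
$$f_b(y)=\max_Q\ y\big(e(b)-\wt Q\big),$$
where $Q$ runs over the quotients of $H^{-1}(bE)$ that lie in $\HH_T$.
\begin{enumerate}[label=(\alph*)]
\item $f_b(w^{-1}y)=y(e(\w b))$ for $y\in\Omega$ and $w\in W_T$. So $f_b$ is linear on each cone of $\Sigma_b$, and at each vertex it has the sign of the label.
\item Suppose that $s\in T$, $sb\in J$ and $y(\alpha_s)\geq0$. Then $sy$ lies in $\Sigma_b\cap\Sigma_{sb}$, and $f_b(sy)\leq f_b(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $N=H^0(bE)$ and $M=H^{-1}(bE)$. Both $bE$ and $\w bE$ lie in $\D^{\leq0}$. So Lemma~\ref{lem:amplitude}(a) gives $H^1(\w N)=0$ and an exact sequence
$$0\to H^1(\w M)\to H^0(\w bE)\to \w N\to0 .$$
Since $wh=h$, we get $e(\w b)=we(b)+\wt H^1(\w M)$. For any quotient $Q$ of $M$, the map $H^1(\w M)\to H^1(\w Q)$ is onto, and therefore
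$$\wt H^1(\w M)\geq\wt H^1(\w Q)\geq-w\wt Q.$$
Equality holds for the quotient $M''$ of Lemma~\ref{lem:amplitude}(b), which lies in $\HH_T$ by Lemma~\ref{lem:support}.

(b) We have $y\in w^{-1}\Omega$ for some $w$ with $\ell(ws)>\ell(w)$. Then $sy$ lies in the simplex $\w sb$, which belongs to both $\Sigma_b$ and $\Sigma_{sb}$. Apply $\w$ to the triangle \eqref{eq:twist} for $bE$. The first term of the result lies in $\D^{\leq0}$, by Lemmas~\ref{lem:directed} and~\ref{lem:amplitude}(c). So $H^0(\w bE)\to H^0(\w sbE)$ is onto, and $e(\w sb)\leq e(\w b)$. Now use (a).
\end{proof}

Call a nonempty simplex of $\XX$ \emph{flat} if all its labels are $0$ and its link has no negative vertex.

\begin{lem}\label{lem:local}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Any two negative vertices of $\XX$ are joined by an edge path of negative vertices.
\item If $\XX$ has a flat simplex, then it has no negative vertex.
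\end{enumerate}
\end{lem}
\begin{proof}
(a) The function $f_b$ is negative along the segment joining two negative vertices of $\Sigma_b$. Each open face met by this segment has a negative vertex, so the statement holds within $\Sigma_b$. By Lemma~\ref{lem:fold}(b), if $\Sigma_b$ has a negative vertex and $sb\in J$, then $\Sigma_b\cap\Sigma_{sb}$ has one too. Given negative vertices in $\Sigma_b$ and $\Sigma_{b'}$, we can therefore connect both to negative vertices of $\Sigma_{b''}$, where $b''\in J$ is an upper bound of $b$ and $b'$.

(b) We induct on $|T|$. The inductive hypothesis, applied to links, shows that each vertex of a flat simplex is flat. It follows that a vertex with label $0$ adjacent to a flat vertex is flat, since the edge joining them is flat.

Suppose that $\Sigma_b$ contains a flat vertex $y$. Then $f_b$ has a local minimum at $y$ with value $0$, so $f_b\geq0$ by convexity. We claim that if $sb\in J$, then $\Sigma_{sb}$ also contains a flat vertex. This will finish the proof: if $\XX$ had a negative vertex, then, as in (a), some $\Sigma_{b''}$ would contain both a flat vertex and a negative vertex, contradicting $f_{b''}\geq0$.

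If $y(\alpha_s)\leq0$, then $y$ itself lies in $\Sigma_{sb}$. So assume $y(\alpha_s)>0$. It suffices to show that $sy$ is flat. The zero set $O$ of $f_b$ is a convex cone and a union of faces, and it contains $sy$ by Lemma~\ref{lem:fold}(b). Unless $O$ is a line and $sy=-y$, there is a path from $y$ to $sy$ in $O-\{0\}$. This gives an edge path with all labels $0$, so $sy$ is flat.

In the remaining case, $O=\R y$ and $y$ is proportional to $\langle\alpha_s,\cdot\rangle$. The family of objects $Q$ in the definition of $f_b$ is closed under dividing by a simple subobject. So the vectors $\wt Q$ span $V_R$ for some $R\subseteq T$. From $f_b(\pm y)=0$ we see that $y$ vanishes on $V_R$. From $f_b\geq0$ we see that $e(b)$ is in the convex hull of the $\wt Q$, so $f_b$ vanishes on the annihilator of $V_R$. This annihilator is therefore $\R y$. Hence $R=T-s$, the generator $s$ commutes with $R$, and our two vertices are $y=A_Rb$ and $sy=A_Rsb$. A neighbor of $sy$ has the form $A_{T-t}gsb$, where $t\in R$, $g\in A_R$ and $gsb=sgb\in U$. Then $gb\in U$, and this neighbor equals $A_{T-t}gb$, which is a neighbor of $y$. So $sy$ is flat.
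\end{proof}

We now pass to the whole group. Let $\mathcal P$ be the graph whose vertices are the cosets $A_Ta$ with $T$ spherical (possibly empty) and $a\in A$, with an edge for each proper inclusion. It is connected, since $\{a\}$ and $\{sa\}$ both lie in $A_{\{s\}}a$.

Fix an object $Y$. For $p=A_Ta$, let $k(p)$ be the least $k\geq0$ such that $H^l(aY)\in\HH_T$ for all $l>k$, and let
$$h(p)=\big(\wt H^{k(p)}(aY)\big)^T\geq0 .$$
These are well defined by Lemma~\ref{lem:support}, and $h(p)\neq0$ if $k(p)>0$. The vectors $h(p)$ form a countable set, so we can choose a linear functional $\nu$ on $V$ that is injective on this set and positive on each $\alpha_s$. The \emph{height} of $p$ relative to $Y$ is the pair $(k(p),\nu(h(p)))$, and we order heights lexicographically. The vector $h(p)$ is determined by $T$ and by its coordinates outside $T$, which are sums of weights $\omega(r)$. So only finitely many values $\nu(h(p))$ lie below any given bound, and the heights are well-ordered.

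\begin{prop}\label{prop:connected}
For every $\eta$, any two vertices of $\mathcal P$ of height at most $\eta$ are joined by a path through vertices of height at most $\eta$.
\end{prop}
\begin{proof}
Let $L(p)$ be the set of neighbors of $p$ of strictly smaller height. It is the union of $L^+(p)$, whose members contain $p$, and $L^-(p)$, whose members are contained in $p$. We will show:
\begin{enumerate}[label=(\roman*)]
\item $L(p)$ is empty or spans a connected subgraph;
\item if $p,p'$ are adjacent and have equal height, then $L(p)$ and $L(p')$ either intersect or are both empty.
\end{enumerate}
These imply the proposition. Choose a path between the given vertices whose maximal height $\eta'$ is least possible, and suppose $\eta'>\eta$. A maximal run $p_1,\dots,p_n$ of vertices of height $\eta'$ is entered from $L(p_1)$ and left through $L(p_n)$. By (i) and (ii) we can bypass it inside $\bigcup_jL(p_j)$. Doing so for every run contradicts the choice of $\eta'$.

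Write $p=A_Ta$, $k=k(p)$ and $h=h(p)$. We first study $L^+(p)$. For spherical $R\supseteq T$, either $k(A_Ra)=k$ and $h(A_Ra)=h^R$, or $k(A_Ra)<k$ and $h^R=0\neq h$. In both cases $A_Ra\in L^+(p)$ if and only if $\nu(h^R)<\nu(h)$.

For any $R$ with $T\subseteq R\subseteq S$, let $v_R$ be the largest vector $v\leq h$ that is subharmonic on $R$. It exists because $0$ is such a vector and coordinatewise suprema preserve subharmonicity. Let $D$ be the set of coordinates where $v_R$ is strictly smaller than $h$, and put $\widehat R=T\cup D$. By maximality, $D\subseteq R$ and $v_R$ is harmonic on $D$. The set $D$ is spherical. Otherwise it would support a nonzero nonnegative vector that is subharmonic on $S$, by Perron--Frobenius, and we could add a small multiple of this vector to $v_R$. For $t\in T-D$ we have
$$0\geq\langle v_R,\alpha_t\rangle=\langle v_R-h,\alpha_t\rangle=\sum_{s\in D}(v_R-h)_s\langle\alpha_s,\alpha_t\rangle,$$
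and each summand is nonnegative. So $t$ commutes with $D$, and $v_R$ is harmonic at $t$. Thus $\widehat R$ is spherical and $v_R=h^{\widehat R}$. Also $v_S\leq v_R$, so $\widehat R\subseteq\widehat S$.

If $A_Ra\in L^+(p)$, then $v_S\leq v_R\leq h^R$. Hence $A_Ra\supseteq A_{\widehat R}a\subseteq A_{\widehat S}a$ is a path in $L^+(p)$, and so $L^+(p)$ is empty or connected. If $h$ is subharmonic on $S$, then $h^R\geq h$ for all spherical $R$, and $L^+(p)$ is empty. If it is not, then $v_S\neq h$ and $A_{\widehat S}a\in L^+(p)$. So whether $L^+(p)$ is empty depends only on $h$.

Next we study $L^-(p)$, for $T\neq\emptyset$, using the complex $\XX=\XX(T,aY[k])$. Let $q=A_Rga$ with $R\subsetneq T$ and $g\in A_T$. Then $k(q)\geq k$. Equality holds exactly when $A_Rg$ meets $U$, by Lemma~\ref{lem:support} and the nonemptiness statement of Lemma~\ref{lem:directed} applied to $R$. In that case we regard $q$ as the simplex $A_Rg$ of $\XX$, and
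$$\nu(h(q))-\nu(h)=\sum_{t\in T-R}e_t(g)\,\nu(\alpha_t^R),\qquad\text{where each }\nu(\alpha_t^R)>0.$$
So every member of $L^-(p)$ has a negative vertex, and every simplex with a negative vertex and no positive label belongs to $L^-(p)$. By Lemma~\ref{lem:local}(a), $L^-(p)$ is empty or connected. Each member of $L^-(p)$ is adjacent to each member of $L^+(p)$, and (i) follows.

For (ii), let $p'\subsetneq p$ have the same height as $p$. Then $h(p')=h$ by the choice of $\nu$. So the sets $L^+(p)\subseteq L^+(p')$ are both empty or both nonempty. Moreover $p'$ is a simplex of $\XX$ with all labels $0$. If $L^-(p)\neq\emptyset$, then by Lemma~\ref{lem:local}(b) the link of $p'$ has a negative vertex, and the simplex spanned by this vertex and $p'$ lies in $L^-(p')$. So the sets $L^-(p')\subseteq L^-(p)$ are also both empty or both nonempty.
\end{proof}

\begin{cor}\label{cor:minimum}
Relative to $X$, every vertex of $\mathcal P$ other than $\{1\}$ is strictly higher than $\{1\}$.
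\end{cor}
\begin{proof}
The neighbors of $\{1\}$ are the spherical subgroups $A_T$ with $T\neq\emptyset$. Since $\langle\wt X,\alpha_s\rangle<0$ for all $s$, we have $(\wt X)^T\geq\wt X$ and $(\wt X)^T\neq\wt X$. So all these neighbors are strictly higher, and Proposition~\ref{prop:connected} applies.
\end{proof}

\begin{prop}\label{prop:proper}
Every ball in $(A,d)$ is finite.
\end{prop}
\begin{proof}
If $H^l(E)=0$, then $E$ is the direct sum of its truncations below and above $l$, because $\Hom^j$ vanishes on $\HH$ for $j\geq3$. So the nonzero layers of an indecomposable object are consecutive. All $\Hom$ sets in $\D$ are finite, and hence, up to shift, there are only finitely many indecomposable objects of bounded mass.

Suppose some ball is infinite. By \eqref{eq:metric} there are then distinct $g,g'$ such that $gP_r$ and $g'P_r$ agree up to shift for every $r$. The element $a=g^{-1}g'$ satisfies $aP_r\cong P_r[n_r]$. By (D1), $n_r=n_{r'}$ for adjacent $r,r'$, so $aX\cong X[n]$ for some $n$. Replacing $a$ by its inverse if necessary, we have $n\geq0$. Then $\{a\}$ is no higher than $\{1\}$, which contradicts Corollary~\ref{cor:minimum}.
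\end{proof}

The next fact is deduced from the $K(\pi,1)$-conjecture in \cite{OAa}. It also follows quickly from the above, by the stabilizer argument of \cite{OAb}.

\begin{prop}\label{prop:torsion}
Artin groups of all types are torsion-free.
\end{prop}
\begin{proof}
We induct on $|S|$, so we may take $A$ irreducible. The spherical and affine cases are known \cite{BS,Del,MS}. Let $F$ be a finite subgroup of an indefinite group $A$, and take heights relative to $Y=\bigoplus_{g\in F}gX$. The vertices of least height are permuted by $F$, acting on the right, and they span a connected subgraph by Proposition~\ref{prop:connected}. They share one vector $h$. If $h$ were zero, they would have height $(0,0)$ relative to $Y$ and so also relative to $X$, contrary to Corollary~\ref{cor:minimum}. Hence $\langle h,\wt X\rangle<0$, and $R=\{s\mid\langle h,\alpha_s\rangle=0\}$ is a proper subset of $S$.

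Every vertex $A_Ta$ of least height has $T\subseteq R$. By connectedness they all lie in a single coset $A_Ra$. So $aFa^{-1}\subseteq A_R$, and $F$ is trivial by induction.
\end{proof}

\section{Dynamics of Coxeter elements}\label{sec:dynamics}
Fix a Coxeter element $c\in A$. From now on implicit constants may depend on $c$. We need two known results.
\begin{itemize}
\item (Speyer \cite{Spe}) In an infinite irreducible Coxeter group, every positive power of a word that uses each generator once is reduced. So Lemma~\ref{lem:amplitude} applies to $c^m$ for all $m\geq0$.
\item (Ringel \cite{Rin}) For a connected generalized Cartan matrix of neither finite nor affine type, the spectral radius of a Coxeter transformation is a simple eigenvalue $\lambda>1$, and all other eigenvalues have smaller modulus.
\end{itemize}
Ringel's theorem applies to the action of $c$ on $\R^I$, since $\chi(u,u)<0$. Order $I$ as the reflections are applied in $c$, and write the adjacency matrix of $\widetilde\Gamma$ as $L+L^{\mathsf T}$ with $L$ strictly lower triangular. Then
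\begin{equation}\label{eq:mesh}
v+cv=Lcv+L^{\mathsf T}v .
\end{equation}
So $c$ acts as $-(1-L)^{-1}(1-L^{\mathsf T})$, a matrix whose inverse is conjugate to its transpose. Hence there are eigenvectors $v^\pm$ of norm $1$ with eigenvalues $\lambda^{\pm1}$, linear functionals $\xi_\pm$, and a number $0<\mu<\lambda$, such that
\begin{equation}\label{eq:linear}
c^{\pm m}v=\lambda^m\xi_\pm(v)v^\pm+O(\mu^m|v|)\qquad(m\geq0).
\end{equation}
Let $K_\pm=\{v\in\R^I\mid c^{\pm m}v\geq0\text{ for all }m\geq0\}$. The next lemma is close to results of de la Pe\~na and Takane on wild quivers \cite{PT}, and its proof contains a form of Levinger's inequality \cite{Lev}.

\begin{lem}\label{lem:linear}
The signs of $v^\pm$ can be chosen so that $v^\pm\geq0$, and then $\chi(v^+,v^-)<0$. There is $\delta>0$ such that $|\xi_+(v)|+|\xi_-(v)|\geq\delta|v|$ for all $v\in K_+\cup K_-$.
\end{lem}
\begin{proof}
Perturb $u$ to a positive vector $u'$ with $\xi_\pm(u')\neq0$ and $\chi(u',\varepsilon_r)<0$ for all $r$. Induction on length shows that $gu'\geq u'$ for every $g$ in the Coxeter group of $\widetilde\Gamma$. By \eqref{eq:linear}, $\xi_\pm(u')v^\pm\geq0$. So we may choose the signs to make $v^\pm\geq0$ and $\xi_\pm(u')>0$. Then
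$$0>\chi(v^+,u')=\chi(v^+,\lambda^{-m}c^{-m}u')\longrightarrow\xi_-(u')\,\chi(v^+,v^-),$$
which proves the first statement.

By compactness, the second statement can fail only if $K_+$ or $K_-$ meets $\ker\xi_+\cap\ker\xi_-$ nontrivially. Such an intersection is a closed convex cone of nonnegative vectors, mapped into itself by $c$ or by $c^{-1}$. By Brouwer's theorem it contains an eigenvector $v$ of $c$ with eigenvalue $\kappa>0$. Since $\xi_\pm(v)=0$, we have $\lambda^{-1}<\kappa<\lambda$.

Put $M_\kappa=(\kappa L+L^{\mathsf T})/(1+\kappa)$ and $M=M_\lambda$. By \eqref{eq:mesh},
$$M_\kappa v=v,\qquad Mv^+=v^+,\qquad M^{\mathsf T}v^-=v^-.$$
As $\widetilde\Gamma$ is connected, all coordinates of $v,v^+,v^-$ are positive. Also $M_\kappa=\theta M+(1-\theta)M^{\mathsf T}$ for some $0<\theta<1$. Set
$$\pi_{ij}=v_i^-M_{ij}v_j^+,\qquad y_i=v_i/v_i^+,\qquad z_i=v_i/v_i^-.$$
The $i$th row and the $i$th column of $(\pi_{ij})$ both sum to $v_i^-v_i^+$, and
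$$\sum_{i,j}\pi_{ij}\Big(\theta\frac{y_j}{y_i}+(1-\theta)\frac{z_i}{z_j}\Big)=\sum_iv_i^-v_i^+\frac{(M_\kappa v)_i}{v_i}=\sum_{i,j}\pi_{ij}.$$
Apply $t\geq1+\log t$ to each ratio on the left. The logarithms cancel, because the row and column sums agree. So equality holds in every term with $\pi_{ij}>0$, and $y_i=y_j$ for all adjacent $i,j$. Then $v$ is a multiple of $v^+$, which contradicts $\kappa<\lambda$.
\end{proof}

Mass vectors do not transform linearly under $A$. Along the powers of $c$, however, every object breaks into pieces whose mass vectors do, up to sign. Call $E$ \emph{pure} if $c^mE$ has exactly one nonzero layer for every $m\in\Z$.

\begin{lem}\label{lem:pure}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For every $E\neq0$ there are pure objects $E_1,\dots,E_n$ such that $x(c^mE)=\sum_jx(c^mE_j)$ for all $m\in\Z$.
\item If $E$ is pure, then $x(c^mE)=\pm c^mx(E)$ for all $m$, and $x(E)\in K_+\cup K_-$.
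\end{enumerate}
\end{lem}
\begin{proof}
(a) If $E$ is not pure, then truncating some $c^{m_0}E$ gives a triangle $E'\to E\to E''$ of nonzero objects with $c^{m_0}E'\in\D^{\leq l}$ and $c^{m_0}E''\in\D^{\geq l+1}$. By Lemma~\ref{lem:amplitude}(a),
\begin{align*}
c^mE'&\in\D^{\leq l+1}, & c^mE''&\in\D^{\geq l+1} &&\text{for } m\geq m_0,\\
c^mE'&\in\D^{\leq l}, & c^mE''&\in\D^{\geq l} &&\text{for } m\leq m_0.
\end{align*}
In both cases all the connecting maps $H^j(c^mE'')\to H^{j+1}(c^mE')$ vanish. So $x(c^mE)=x(c^mE')+x(c^mE'')$ for every $m$, and we conclude by induction on $|E|$.

(b) Let $l_m$ be the degree of the layer of $c^mE$. Then $x(c^mE)=(-1)^{l_m-l_0}c^mx(E)$. By Lemma~\ref{lem:amplitude}(a), $0\leq l_{m'}-l_m\leq1$ whenever $m\leq m'$. So $l_m$ is constant on $m\geq0$ or on $m\leq0$.
\end{proof}

Call a nonzero object $E$ \emph{balanced} if $|c^mE|\geq|E|$ for all $m$. Masses are positive integers, so every nonzero object has a balanced object in its $\langle c\rangle$-orbit.

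\begin{prop}\label{prop:northsouth}
Uniformly over all balanced objects $E$, we have
$$\log|c^mE|\approx\log|E|+|m|\log\lambda,\qquad\text{and}\qquad \frac{x(c^mE)}{|c^mE|}\to v^\pm\ \text{ as } m\to\pm\infty.$$
\end{prop}
\begin{proof}
Take $E_1,\dots,E_n$ as in Lemma~\ref{lem:pure}(a), and set $a_\pm=\sum_j|\xi_\pm(x(E_j))|$. Then $a_\pm=O(|E|)$. The vector $x(c^mE_j)$ is the coordinatewise absolute value of $c^mx(E_j)$. Since $v^\pm\geq0$, summing \eqref{eq:linear} over $j$ gives
$$x(c^{\pm m}E)=\lambda^ma_\pm v^\pm+O(\mu^m|E|)\qquad(m\geq0).$$
Both assertions follow once $a_\pm/|E|$ is bounded away from $0$; for bounded $m$, the lower bound on $|c^mE|$ comes from $E$ being balanced.

Apply Lemma~\ref{lem:linear} to the mass vectors of the pure objects $c^mE_j$ and add. For every $m\in\Z$ we get
$$\lambda^ma_++\lambda^{-m}a_-\geq\delta|c^mE|\geq\delta|E|.$$
Choose $m_0$, independently of $E$, so that $\lambda^{-m_0}a_\pm\leq\delta|E|/2$. Taking $m=\pm m_0$ gives $a_\pm\geq\lambda^{-m_0}\delta|E|/2$.
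\end{proof}

For a nonempty set $\gamma\subseteq A$, let $\pi_\gamma(g)$ be the set of points of $\gamma$ nearest to $g$ in the metric $d$. It is nonempty by Proposition~\ref{prop:proper}. Let $C=\langle c\rangle$.

\begin{prop}\label{prop:contract}
We have $d(1,c^m)\approx|m|\log\lambda$. Moreover, there is a constant $D_0$ such that the following hold for all $g,g'\in A$, $p\in\pi_C(g)$ and $p'\in\pi_C(g')$.
\begin{enumerate}[label=(\alph*)]
\item $d(g,q)\approx d(g,p)+d(p,q)$ for every $q\in C$.
\item If $d(p,p')\geq D_0$, then $d(g,g')\approx d(g,p)+d(p,p')+d(p',g')$.
\end{enumerate}
\end{prop}
\begin{proof}
For each $g$ choose $n(g)$ so that $c^{-n(g)}gX$ is balanced. By \eqref{eq:metric} and Proposition~\ref{prop:northsouth},
$$d(g,c^m)\approx d(g,c^{n(g)})+|m-n(g)|\log\lambda .$$
The case $g=1$ gives the first assertion. The formula also shows that $p$ is uniformly close to $c^{n(g)}$, and (a) follows.

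Since $\chi(v^+,v^-)<0$, there are $\epsilon>0$ and neighborhoods $N^\pm$ of $v^\pm$ such that $\chi\leq-\epsilon$ on $N^-\times N^+$. Assume $n(g)\leq n(g')$, and let $m$ be an integer nearest to their average. Put $E=c^{-m}gX$ and $E'=c^{-m}g'X$. If $D_0$ is large enough, Proposition~\ref{prop:northsouth} gives $x(E)/|E|\in N^-$ and $x(E')/|E'|\in N^+$. By Lemma~\ref{lem:intersection},
$$\epsilon|E||E'|\leq i(E,E')\leq 2|E||E'|.$$
As $i(E,E')=i(gX,g'X)$, this says that $d(g,g')\approx d(g,c^m)+d(c^m,g')$. Now (b) follows from (a) and the first assertion.
\end{proof}

\section{The main theorem}\label{sec:main}
A loxodromic element $c$ of a group acting on a hyperbolic space is \emph{WPD} if, for every point $o$ and every $D>0$, there is $m$ such that only finitely many group elements move both $o$ and $c^mo$ by at most $D$. It is enough to check this for one point $o$. A group that has such an element and is not virtually cyclic is acylindrically hyperbolic \cite[Thm 1.2]{Osin}.

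To build the hyperbolic space we use the following construction of Bestvina, Bromberg and Fujiwara.

\begin{thm}[{\cite[Thms A and B]{BBF}}]\label{thm:bbf}
Let $\mathbf Y$ be a collection of isometric copies of a quasi-tree, with nonempty subsets $\pi_\gamma(\gamma')\subseteq\gamma$ given for all distinct $\gamma,\gamma'\in\mathbf Y$. Put $d_\gamma(\gamma',\gamma'')=\operatorname{diam}(\pi_\gamma(\gamma')\cup\pi_\gamma(\gamma''))$. Suppose that for some $\theta$:
\begin{enumerate}[label=(P\arabic*),start=0]
\item every $\pi_\gamma(\gamma')$ has diameter at most $\theta$;
\item for distinct $\gamma,\gamma',\gamma''$, at most one of $d_\gamma(\gamma',\gamma'')$, $d_{\gamma'}(\gamma,\gamma'')$, $d_{\gamma''}(\gamma,\gamma')$ exceeds $\theta$;
\item for any $\gamma',\gamma''$, only finitely many $\gamma$ have $d_\gamma(\gamma',\gamma'')>\theta$.
\end{enumerate}
Then the members of $\mathbf Y$ embed isometrically and disjointly in a quasi-tree $\mathcal C(\mathbf Y)$, in which the nearest point projection of one member to another has uniformly bounded diameter. An isometric group action on $\bigsqcup\mathbf Y$ that preserves the sets $\pi_\gamma(\gamma')$ extends to $\mathcal C(\mathbf Y)$.
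\end{thm}

The verification of these axioms below follows the usual pattern for a contracting axis. We give the details because $d$ is not a geodesic metric.

\begin{thm}\label{thm:general}
Let $A$ be an irreducible Artin group that is neither spherical nor affine, and let $c$ be a Coxeter element. Then $A$ acts on a quasi-tree so that $c$ is loxodromic and WPD. The commensurator of $\langle c\rangle$ in $A$ is infinite cyclic.
\end{thm}
\begin{proof}
Let $G=\{g\in A\mid gCg^{-1}\cap C\neq\{1\}\}$ be the commensurator of $C=\langle c\rangle$. Since $d$ is left-invariant, Proposition~\ref{prop:contract}(a),(b) hold for every coset $gC$, with the same constants.

Suppose that $z,z'\in gC$ have nearest points $c^n$ and $c^{n'}$ in $C$, with $n<n'$ and $d(c^n,c^{n'})\geq D_0$. Let $n\leq m\leq n'$ and $q\in\pi_{gC}(c^m)$. Applying Proposition~\ref{prop:contract} first to $C$ and then to $gC$, we get
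$$d(z,z')\approx d(z,c^m)+d(c^m,z')\approx d(z,q)+2d(c^m,q)+d(q,z').$$
By the triangle inequality, $d(c^m,q)$ is uniformly bounded. So there is a ball $B$ about $1$, independent of $g,z,z'$, such that
\begin{equation}\label{eq:ball}
c^{-m}gC\cap B\neq\emptyset\qquad\text{for } n\leq m\leq n'.
\end{equation}
This ball is finite by Proposition~\ref{prop:proper}.

If $n'-n\geq|B|$, then two of the cosets in \eqref{eq:ball} coincide, and $g\in G$. Thus the sets $\pi_C(gC)$ with $g\notin G$ have uniformly bounded diameter. If instead $g\in G$, then $gC$ is invariant under a nontrivial power of $c$. So $\pi_C(gC)$ is unbounded in both directions, and \eqref{eq:ball} with $m=0$ shows that $gC$ meets $B$. Hence $C$ has finite index in $G$. A torsion-free virtually cyclic group is cyclic, so $G\cong\Z$ by Proposition~\ref{prop:torsion}.

The subgroup $G$ is at finite Hausdorff distance from $C$. By Proposition~\ref{prop:contract}(a), $\pi_G(g)$ is uniformly close to $\pi_C(g)$. So (a) and (b) of that proposition hold for all the cosets $gG$, with larger constants.

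Let $\mathbf Y$ be the set of these cosets, each made into a copy of the Cayley graph of $\Z$. On each of them $d$ is quasi-isometric to the graph metric, with uniform constants. Define $\pi_\gamma(\gamma')=\bigcup_{z\in\gamma'}\pi_\gamma(z)$. These data are $A$-equivariant. By (b), points at bounded distance have projections at bounded distance. So (P0) follows from the bound on $\pi_C(gC)$.

For (P1), fix $z\in\gamma''$ and $z'\in\pi_{\gamma'}(z)$. If $d_\gamma(\gamma',\gamma'')$ is large enough, then by (P0) the projections of $z$ and $z'$ to $\gamma$ are far apart. Then (b) gives
$$d(z,\gamma')=d(z,z')>d(z,\gamma).$$
If $d_{\gamma'}(\gamma,\gamma'')$ were also large, we would get the opposite inequality.

For (P2), fix $z\in\gamma'$ and $z'\in\gamma''$. If $d_\gamma(\gamma',\gamma'')$ is large enough, then (b) gives $d(z,\gamma)\leq d(z,z')$. By Proposition~\ref{prop:proper}, only finitely many cosets $\gamma$ satisfy this.

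By Theorem~\ref{thm:bbf}, $A$ acts on the quasi-tree $\mathcal C(\mathbf Y)$. The element $c$ translates the isometrically embedded line $G$, so it is loxodromic. Suppose that $g$ moves each of the points $1$ and $c^m$ of this line by at most $D$. Then the nearest point projection of the line $gG$ to $G$ has diameter at least $m-4D$. For large $m$ this forces $g\in G$, and only finitely many elements of $G$ move $1$ by at most $D$. So $c$ is WPD.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $A$ be irreducible of infinite type. If $A$ is affine, it is acylindrically hyperbolic by \cite{Cal}. Otherwise Theorem~\ref{thm:general} provides a loxodromic WPD element. The group $A$ is not virtually cyclic, because each subgroup $A_{\{s,t\}}$ is free of rank $2$ or contains $\Z^2$. So $A$ is acylindrically hyperbolic in this case too.

The center of $A$ is then finite by \cite[Cor 7.3]{Osin}, and trivial by Proposition~\ref{prop:torsion}. The remaining case of Conjecture~\ref{conj:ah} is the spherical one, which is the main result of \cite{CW}.
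\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
A countable acylindrically hyperbolic group with no nontrivial finite normal subgroup is $C^*$-simple \cite[Thm 2.35]{DGO}. A finite direct product of $C^*$-simple groups is $C^*$-simple, and a $C^*$-simple group has no nontrivial amenable normal subgroup; see \cite{dlH}. With Theorem~\ref{t:main} and Proposition~\ref{prop:torsion}, this gives (a)$\Rightarrow$(b)$\Rightarrow$(c). The elements with finite conjugacy class form an amenable normal subgroup that contains the center, so (c)$\Rightarrow$(d)$\Rightarrow$(e). A spherical factor has nontrivial center, so (e)$\Rightarrow$(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:morse}]
Loxodromic WPD elements of finitely generated groups are Morse, by \cite[Thm 1.4]{Osin} and \cite{Sis}. The centralizer of a nontrivial power of $c$ contains $c$ and lies in the commensurator of $\langle c\rangle$. Both statements therefore follow from Theorem~\ref{thm:general}.
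\end{proof}

\begin{thebibliography}{CMM24}

\bibitem[BK22]{BK} F. Barbacovi and K. Kikuta, \emph{Spherical twists, relations and the center of autoequivalence groups of K3 surfaces}, arXiv:2210.00228.

\bibitem[BKT14]{BKT} P. Baumann, J. Kamnitzer and P. Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES \textbf{120} (2014).

\bibitem[BBF15]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem[BT11]{BT} C. Brav and H. Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. \textbf{351} (2011).

\bibitem[BS72]{BS} E. Brieskorn and K. Saito, \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. \textbf{17} (1972).

\bibitem[Cal22]{Cal} M. Calvez, \emph{Euclidean Artin--Tits groups are acylindrically hyperbolic}, Groups Geom. Dyn. \textbf{16} (2022).

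\bibitem[CW17]{CW} M. Calvez and B. Wiest, \emph{Acylindrical hyperbolicity and Artin--Tits groups of spherical type}, Geom. Dedicata \textbf{191} (2017).

\bibitem[CMM24]{CMM} R. Charney, A. Martin and R. Morris-Wright, \emph{Acylindrical hyperbolicity for Artin groups with a visual splitting}, arXiv:2404.11393.

\bibitem[CM19]{CM} R. Charney and R. Morris-Wright, \emph{Artin groups of infinite type: trivial centers and acylindrical hyperbolicity}, Proc. Amer. Math. Soc. \textbf{147} (2019).

\bibitem[CP01]{CP} J. Crisp and L. Paris, \emph{The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group}, Invent. Math. \textbf{145} (2001).

\bibitem[DGO17]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

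\bibitem[Del72]{Del} P. Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972).

\bibitem[dlH07]{dlH} P. de la Harpe, \emph{On simplicity of reduced $C^*$-algebras of groups}, Bull. Lond. Math. Soc. \textbf{39} (2007).

\bibitem[HL24]{HL} E. Heng and A. Licata, \emph{Stability conditions on Calabi--Yau categories associated to Coxeter groups}, preprint, 2024.

\bibitem[HK01]{HK} R. S. Huerfano and M. Khovanov, \emph{A category for the adjoint representation}, J. Algebra \textbf{246} (2001).

\bibitem[IU05]{IU} A. Ishii and H. Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005).

\bibitem[JS23]{JS} K. Jankiewicz and K. Schreve, \emph{The $K(\pi,1)$-conjecture implies the center conjecture for Artin groups}, J. Algebra \textbf{615} (2023).

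\bibitem[KO24]{KO} M. Kato and S. Oguni, \emph{Acylindrical hyperbolicity and the centers of Artin groups that are not free of infinity}, arXiv:2406.09432.

\bibitem[KS02]{KS} M. Khovanov and P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[Lev70]{Lev} B. W. Levinger, \emph{An inequality for nonnegative matrices}, Notices Amer. Math. Soc. \textbf{17} (1970).

\bibitem[MS17]{MS} J. McCammond and R. Sulway, \emph{Artin groups of Euclidean type}, Invent. Math. \textbf{210} (2017).

\bibitem[Min96]{Min} Y. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. \textbf{473} (1996).

\bibitem[Ope26a]{OAa} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[Ope26b]{OAb} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint, 2026, \url{https://github.com/openai/math}.

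\bibitem[Osi16]{Osin} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[PT90]{PT} J. A. de la Pe\~na and M. Takane, \emph{Spectral properties of Coxeter transformations and applications}, Arch. Math. \textbf{55} (1990).

\bibitem[Rin94]{Rin} C. M. Ringel, \emph{The spectral radius of the Coxeter transformations for a generalized Cartan matrix}, Math. Ann. \textbf{300} (1994).

\bibitem[Sch11]{Sch} O. Schn\"urer, \emph{Perfect derived categories of positively graded DG algebras}, Appl. Categ. Structures \textbf{19} (2011).

\bibitem[ST01]{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001).

\bibitem[Sis16]{Sis} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. \textbf{283} (2016).

\bibitem[Spe09]{Spe} D. Speyer, \emph{Powers of Coxeter elements in infinite groups are reduced}, Proc. Amer. Math. Soc. \textbf{137} (2009).

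\bibitem[vdL83]{vdL} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem[Vas22]{Vas} N. Vaskou, \emph{Acylindrical hyperbolicity for Artin groups of dimension 2}, Geom. Dedicata \textbf{216} (2022).

\end{thebibliography}
\end{document}
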